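# The Lee–Huang–Yang formula in a periodic potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a dilute three-dimensional Bose gas with a bounded repulsive interaction of finite range, placed in an arbitrary bounded periodic potential. We compute the first two terms of its ground state energy in the thermodynamic limit. They have the Lee–Huang–Yang form, and they depend on the two potentials only through the effective mass tensor and one two-body constant. The first Bloch band need not be isolated. The proof keeps a small energy window at the bottom of this band and eliminates the other states by a Feshbach–Schur argument.

## 1. Introduction

### 1.1. History of the problem and plan of the paper

Building on Bogoliubov's theory, Lee, Huang and Yang [LHY] predicted that a Bose gas of density $\rho$ and scattering length $a$ has the energy density
$$4\pi a\rho^2\Big(1+\frac{128}{15\sqrt\pi}\sqrt{\rho a^3}+o\big(\sqrt{\rho a^3}\big)\Big).$$
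The first term was established by Dyson [D] and by Lieb and Yngvason [LY]. For the second term, the upper bound is due to Yau and Yin [YY], after [ESY], and was extended in [BCS, BBCOS]. The lower bound is due to Fournais and Solovej [FS].

These results concern translation invariant gases. For a gas in an optical lattice one expects the same formula with effective parameters. Mokrzański, Napiórkowski and Wojtkiewicz [MNW] recently proved the *first* term for Bose–Hubbard models on Bravais lattices. We know of no proof of the second term in a periodic medium, nor of the first term for a periodic Schrödinger operator. Here we prove both terms for such operators. The difficulty is that a collision involves all the Bloch bands, and the centre of mass does not separate.

Our starting point is the method of Cornean, Helffer and Purice [CHP] for one particle in a weak magnetic field. They use the first band only near its minimum and attach localized quasi Wannier functions to this window. They then remove the other states by a Schur complement at zero energy, although the coupling to those states is not small. We apply this scheme to the pair interaction, with a window that shrinks with the density. A smooth cut-off replaces their orthogonal projection. The other borrowed ideas are credited in Subsection 2.3.

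The paper has the following parts:

- The rest of this section introduces the model and the Bloch–Floquet theory.
- Section 2 states the results and outlines the proof.
- Section 3 treats the two-body problem, and Section 4 bounds the correlation functions of the ground state.
- Section 5 derives a one band effective Hamiltonian. Section 6 analyses it and proves the lower bound.
- Section 7 proves the upper bound.

### 1.2. Notation

Let $\Gamma\subset\mathbb R^3$ be a lattice with elementary cell $\mathcal C$ and dual lattice $\Gamma_*$. We work on the tori $\Lambda=\mathbb R^3/2^l\Gamma$, and $l\to\infty$ is always the first limit taken. Decaying kernels on $\mathbb R^3$ are tacitly periodized. We write
$$\langle x\rangle=(1+|x|^2)^{1/2},\qquad D=-i\nabla,\qquad đk=(2\pi)^{-3}dk,\qquad ⨍=|\Lambda|^{-1}\!\int_\Lambda .$$
Constants $c,C$ depend only on the lattice and the potentials, unless stated otherwise.

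Fix an even function $\chi\in C_c^\infty(\mathbb R^3;[0,1])$, equal to $1$ for $|k|\le1$ and to $0$ for $|k|\ge2$. Let $\chi_s$ be the convolution kernel of $\chi(sD)$, and let $\theta_s$ be the periodization of $\langle x/s\rangle^{-4}$.

If $f$ is $\Gamma$-periodic and all frequencies of $b$ lie in a ball around $0$ containing no other point of $\Gamma_*$, then
$$⨍ fb=⨍ f\;⨍ b. \tag{1.1}$$

### 1.3. The Hamiltonian

Let $V\in L^\infty(\mathbb R^3)$ be real and $\Gamma$-periodic, and put $h=-\Delta+V$. Adding a constant, we assume $\inf\sigma(h)=0$. Let $\varphi$ be the positive periodic solution of $h\varphi=0$ with $⨍\varphi^2=1$. It is bounded above and below by positive constants, and
$$\langle\varphi u,h\varphi u\rangle=\int\varphi^2|\nabla u|^2. \tag{1.2}$$
We denote by $E_N$ the lowest eigenvalue of
$$H_N=\sum_{i=1}^Nh_i+\sum_{i<i'}v(x_i-x_{i'})\qquad\text{on }L^2_{\rm sym}(\Lambda^N).$$
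Let $e_-(\rho)$ and $e_+(\rho)$ be the lower and upper limits of $E_N/|\Lambda|$ as $l\to\infty$ and $N/|\Lambda|\to\rho$. We shall not need the standard fact that they coincide.

### 1.4. Bloch–Floquet theory

A periodic operator $Z$ has fibres $Z(k)$ on $L^2(\mathbb R^3/\Gamma)$, defined by $Z(e^{ikx}u)=e^{ikx}Z(k)u$. On $\Lambda$ it acts through the fibres with $k\in2^{-l}\Gamma_*$. We write Riemann sums over these $k$ as integrals over the Brillouin zone, since the difference vanishes as $l\to\infty$.

Comparison with the Laplacian through (1.2) gives $h(k)\ge c\,{\rm dist}(k,\Gamma_*)^2$, as in [KS]. For some $k_0>0$ and $|k|\le k_0$, the lowest eigenvalue $\lambda(k)$ is simple, even and analytic. Its eigenprojection $\pi_0(k)$ is analytic too. Thus
$$\lambda(k)=k\cdot Mk+O(|k|^4)$$
with a positive definite matrix $M$. For large $r$, the operator $\varphi\chi(rD)\varphi$ has the fibres $\chi(rk)\pi_0(0)$.

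The kernel $z$ of a periodic operator is a function on $\mathcal Y=(\mathbb R^3\times\mathbb R^3)/\Gamma$, where $\Gamma$ acts diagonally. We use the norm
$$\|z\|_{\mathcal Y}^2=|\mathcal C|^{-1}\int_{\mathcal C}\int_{\mathbb R^3}|z(x,y)|^2dy\,dx=\int\|Z(k)\|_{\rm HS}^2\,đk .$$
Differentiation in $k$ corresponds to multiplication by $-i(x-y)$.

A family of periodic operators is called **$r$-local** if $\|\partial_k^\alpha Z(k)\|\le C_\alpha r^{|\alpha|}$ for all $\alpha$. Mollifying in $k$ at scale $1/s$ approximates $Z$, up to $O((r/s)^n)$ for every $n$, by an operator of range $s$. Hence, for any two sets $B,B'$,
$$\|1_BZ1_{B'}\|\le C_n\langle{\rm dist}(B,B')/r\rangle^{-n}. \tag{1.3}$$
By Schur's test, $Z$ is then uniformly bounded on the spaces $L^2(\theta_r(x-z)dx)$.

## 2. The main results

### 2.1. The coupling constant

**Hypothesis 2.1.** The function $v$ is even, nonnegative, bounded and compactly supported. It is bounded below by a positive constant near the origin.

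On $\mathcal Y$ put $\Phi=\varphi\otimes\varphi$ and $h^{(2)}=h_x+h_y$. Define
$$\mathcal E(\zeta)=\langle\zeta,h^{(2)}\zeta\rangle_{\mathcal Y}+\langle\Phi-\zeta,v(\Phi-\zeta)\rangle_{\mathcal Y},\qquad g=\inf_{\zeta\in C_c^\infty(\mathcal Y)}\mathcal E(\zeta).$$
For $V=0$ we have $M=1$ and $g=8\pi a$.

### 2.2. Statements

Set
$$c_M=\frac12\int_{\mathbb R^3}\Big(\sqrt{m^2+2m}-m-1+\frac1{2m}\Big)\Big|_{m=p\cdot Mp}\,đp=\frac{2\sqrt2}{15\pi^2\sqrt{\det M}}. \tag{2.1}$$

**Theorem 2.2.** *Let $V$ be any bounded periodic potential and assume Hypothesis 2.1. Then $g>0$ and, as $\rho\to0$,*

(i) $\;e_-(\rho)\ge\frac12g\rho^2+c_M(g\rho)^{5/2}-o(\rho^{5/2})$,

(ii) $\;e_+(\rho)\le\frac12g\rho^2+c_M(g\rho)^{5/2}+o(\rho^{5/2})$.

Rewriting the constants gives the familiar form.

**Corollary 2.3.** *With $d_*=(\det M)^{1/3}$ and $a_*=g/(8\pi d_*)$,*
$$e_\pm(\rho)=4\pi d_*a_*\rho^2\Big(1+\frac{128}{15\sqrt\pi}\sqrt{\rho a_*^3}+o(\sqrt\rho)\Big).$$

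Neither $V$ nor $v$ is assumed small. Hard cores and magnetic fields are not covered.

### 2.3. Outline of the proof

1. At chemical potential $\mu$, we bound the $n$-point functions of the ground state by $(C\mu)^n$. This combines the cell method of [LY] (see also [LuS]) with a heat kernel argument of Lieb and Seiringer [LS].

2. We keep the window $|k|\lesssim\sqrt\mu/\delta$ of the first band and eliminate its complement. This replaces $v$ by a soft interaction, with an error $O(\delta^{1/2}\mu^{5/2})$. The result is a second order form of the generalized Dyson lemma of [LSS]. For $V=0$, a square is completed in the interaction in [BFS, FS], and a two-body Feshbach–Schur map is used by Brooks [Br].

3. We bound the effective Hamiltonian from below by Barta's inequality. The vector field is a truncated linear function of the density fluctuations, that is, of the collective variables of Bogoliubov and Zubarev.

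4. For the upper bound, we dress a quasi-free state of the kind used in [ESY] by a product of local unitaries.

## 3. The two-body problem at zero energy

By (1.2) and Hardy's inequality, $\||x-y|^{-1}\zeta\|_{\mathcal Y}^2\le C\langle\zeta,h^{(2)}\zeta\rangle_{\mathcal Y}$. So $\mathcal E$ has a unique minimizer $\eta$ in the completion of $C_c^\infty(\mathcal Y)$ for this energy norm. It is real and symmetric. With $F=\Phi-\eta$ and $G=vF$ we have
$$h^{(2)}\eta=G,\qquad g=\langle\eta,h^{(2)}\eta\rangle_{\mathcal Y}+\langle F,vF\rangle_{\mathcal Y}=\langle\Phi,G\rangle_{\mathcal Y}. \tag{3.1}$$
If $g$ were zero, we would get $\eta=0$ and $v\Phi=0$. Hence $g>0$.

We regard $\eta$ and $G$ also as periodic operators. Let $\mathcal J=2h\eta$, with real kernel $j$.

**Lemma 3.1.** *For $|k|\le k_0$,*
$$\eta(k)=\frac{g+O(|k|^2)}{2\lambda(k)}\,\pi_0(k)+\eta_{\rm reg}(k).$$
*The kernels of $\eta_{\rm reg}(k)$, and of $\eta(k)$ for $k\notin\Gamma_*$, depend smoothly on $k$ in $H^2$. The family $\mathcal J(k)$ is smooth everywhere in Hilbert–Schmidt norm, and*
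$$j(x,y)+j(y,x)=2G(x,y),\qquad\pi_0(0)\mathcal J(0)=g\pi_0(0),$$
$$\int{\rm Tr}\,\mathcal J^*h^{-1}\mathcal J\,đk=2\langle\eta,h^{(2)}\eta\rangle_{\mathcal Y}.$$

*Proof.* In the fibres, (3.1) reads $h(k)\eta(k)+\eta(k)h(k)=G(k)$. The right side is smooth in $k$, because $G$ has compact support.

The map $X\mapsto h(k)X+Xh(k)$ is an analytic family of elliptic operators on $(\mathbb R^3/\Gamma)^2$, invertible for $k\notin\Gamma_*$. Near $k=0$ its only small eigenvalue is $2\lambda(k)$, with eigenvector $\pi_0(k)$. The corresponding coefficient of $G(k)$ is $t(k)={\rm Tr}\,\pi_0(k)G(k)$. It is even, since $h$ and $G$ are real and symmetric, and $t(0)=g$. This proves the first assertions.

Near zero, $\mathcal J=t\pi_0+2h\eta_{\rm reg}$ is smooth, and $\pi_0(0)h(0)=0$ gives the second identity. The other two follow from the symmetry of $\eta$. ∎

In particular, $\langle x-y\rangle^nj\in L^2(\mathcal Y)$ for every $n$, and
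$$\int\varphi(x)j(x,y)\,dx=g\varphi(y). \tag{3.2}$$

## 4. A priori bounds for the ground state

A box of side $s$ is a translate of $s\mathcal C$. Write $d\omega=\prod_i\varphi(x_i)^2dx_i$.

**Lemma 4.1.** *For a box $B$ of side $s\ge1$ and any $u\in H^1(B^n)$,*
$$\int_{B^n}\Big(\sum_i|\nabla_iu|^2+\sum_{i<i'}v(x_i-x_{i'})|u|^2\Big)d\omega\ge c\,\frac{n(n-1)}{s^3}\int_{B^n}|u|^2d\omega .$$

*Proof.* Choose $s_0\le1$ such that $v(x-y)\ge c$ on boxes of side $2s_0$. Let $s\ge s_0$ and $y\in B$, and let $\bar f$ be the mean of $f$ over $B$. The Sobolev inequality $\|f-\bar f\|_6\le C\|\nabla f\|_2$ gives $|\bar f|^2\le C\int_B(|\nabla f|^2+v(\cdot-y)|f|^2)$. With Poincaré's inequality, this bounds the two-particle energy from below by $cs^{-3}$. Grouping the particles in pairs, the $n$-particle energy is at least $c(n-1)s^{-3}$.

For $n\ge2$ put $p=\lfloor(n/2)^{1/3}\rfloor$. If $s/p\ge s_0$, cut $B$ into $p^3$ equal boxes. The energy is then at least $c(n-p^3)p^3s^{-3}\ge cn^2s^{-3}$.

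Otherwise use $p'=\lfloor s/s_0\rfloor\le p$ instead. The interaction inside the small boxes is at least $c(n^2/p'^3-n)\ge cn^2s^{-3}$. ∎

In Sections 4–6, $\mu>0$ is small and $N$ minimizes $E_N-\mu N$. The minimum exists by Lemma 4.1, and we write it as $|\Lambda|\,\Omega_\Lambda(\mu)$. Thus
$$E_{N-n}\ge E_N-n\mu. \tag{4.1}$$
Let $\Psi$ be a real normalized ground state of $H_N$, and let $\mathbb E$ be the expectation with respect to $\Psi^2$. Using the annihilation operators $a_x$, put
$$\Psi_1(x)=a_x\Psi,\qquad\Psi_2(x,y)=a_xa_y\Psi,\qquad\rho^{(n)}(x_1,\dots,x_n)=\|a_{x_1}\cdots a_{x_n}\Psi\|^2 .$$

**Proposition 4.2.** *We have $\rho^{(n)}\le(C\mu)^n$ for $1\le n\le c\mu^{-1/4}$.*

*Proof.* **Step 1.** Let $\ell=\mu^{-1/2}$, $\theta=\theta_\ell(\cdot-z)$ and $X=X_z=\sum_i\theta(x_i)$. Put $f_i=\theta(x_i)^{1/2}e^{tX}$ with $t\ge0$. The eigenvalue equation gives
$$\langle f_i\Psi,(H_N-E_N)f_i\Psi\rangle=\mathbb E|\nabla f_i|^2 .$$
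Apply (4.1) to the particles other than $i$, and use $|\nabla\theta|\le C\theta/\ell$. This yields
$$\sum_i\Big\langle f_i\Psi,\Big(h_i+\sum_{i'\ne i}v(x_i-x_{i'})\Big)f_i\Psi\Big\rangle\le C\mu\,\mathbb E\,e^{2tX}(X+t^2X^2).$$

Cut $\Lambda$ into boxes $B$ of side comparable to $\ell$. On each of them $\theta$ is comparable to a constant $\theta_B$, and $\sum_B\theta_B\le C$. Let $N_B$ be the number of particles in $B$. Use (1.2), and Lemma 4.1 for $u=e^{tX}\Psi/\prod_i\varphi(x_i)$. The left side above is then at least
$$\mathbb E\,e^{2tX}\Big(c\ell^{-3}\sum_B\theta_BN_B(N_B-1)-C\mu X\Big)\ge\mathbb E\,e^{2tX}\big(c\ell^{-3}X^2-C\mu X\big).$$

For $t^2\le c/\ell$ we obtain $\mathbb E\,e^{2tX}X^2\le C\ell\,\mathbb E\,e^{2tX}X$. By Cauchy–Schwarz, $\mathbb E\,e^{2tX}X\le C\ell\,\mathbb E\,e^{2tX}$. Integration in $t$ gives $\mathbb E\,e^{2tX}\le e^{C\ell t}$. Taking $2t=n/\ell$, we find
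$$\mathbb EX_z^n\le(C\ell)^n\qquad\text{for }n\le c\sqrt\ell .$$

**Step 2.** By (4.1), the operator $H_N-E_N+n\mu$ is the sum of $h_1+\dots+h_n$, a nonnegative operator in the other variables, and a nonnegative potential. Trotter's formula, applied to $\Psi=e^{-(H_N-E_N)/\mu}\Psi$, gives
$$\sqrt{\rho^{(n)}}\le e^n\,(e^{-h/\mu})^{\otimes n}\sqrt{\rho^{(n)}} .$$
By (1.2), the Gaussian upper bound for uniformly elliptic operators [SC] applies: $0\le e^{-th}(x,y)\le Ct^{-3/2}e^{-c|x-y|^2/t}$ on $\mathbb R^3$ for all $t>0$. So the kernel of $e^{-h/\mu}$ is at most $C\ell^{-3}\theta_\ell(x-y)$. The Cauchy–Schwarz and Hölder inequalities now give
$$\rho^{(n)}(z_1,\dots,z_n)\le C^n\ell^{-3n}\,\mathbb E\prod_iX_{z_i}\le(C\mu)^n.\qquad∎$$

From now on $\delta>0$ is small, $\mu$ is small depending on $\delta$, and
$$r=\delta\mu^{-1/2},\qquad\nu(z)=r^{-3}\sum_i\theta_r(x_i-z).$$
The local density $\nu(z)$ is a multiplication operator on Fock space. Unmarked constants do not depend on $\delta$. For Fock-valued functions on $\Lambda$ or $\Lambda^2$, the $L^2$ scalar product divided by $|\Lambda|$ is denoted by $\langle\cdot,\cdot\rangle_\Lambda$.

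**Corollary 4.3.** *We have $\mathbb E\,\nu(z)^2\le C\mu^2$. If $Z$ is $r$-local and $p\in\{1,2\}$, then*
$$r^{-3}⨍ dz\int_\Lambda\theta_r(x-z)\,\|\nu(z)^{p/2}(Z\Psi_1)(x)\|^2dx\le C\mu^p\|Z\Psi_1\|_\Lambda^2+C\mu^{10}.$$
*The same bound holds for $⨍\|\nu(x)^{p/2}(Z\Psi_1)(x)\|^2dx$.*

*Proof.* Let $n=\lfloor c\mu^{-1/4}\rfloor$, so that $n\le\mu r^3$. By Proposition 4.2, the $n$-th moment of $r^3\nu(z)$ is at most its value for a Poisson process of intensity $C\mu$. That value is at most $C^n(\mu r^3+n)^n$. Hence $\mathbb E\,\nu(z)^n\le(C_1\mu)^n$.

The configurations with $\nu(z)\le2C_1\mu$ give the first term of the bound. On the others we remove $Z$ by its weighted boundedness, noting that it commutes with $\nu(z)$. Deleting a particle decreases $\nu$, so what remains is at most
$$C\sup_z\mathbb E\big[\nu(z)^{p+1}1_{\nu(z)>2C_1\mu}\big]\le C2^{-n}.$$
The last assertion follows from $\nu(x)\le C\nu(z)$ for $|x-z|\le r$. ∎

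## 5. The reduction to the energy window

### 5.1. The window and its quasi Wannier functions

Let $L$ be the periodic operator with fibres $\chi(rk)\pi_0(k)$. It commutes with $h$, and $L\varphi=\varphi$. Errors will be measured by
$$\mathcal D=\langle\Psi_1,\mathfrak d\Psi_1\rangle_\Lambda,\qquad\mathfrak d=\min(h,r^{-2}).$$
The packets $\varphi\,\chi_{20r}(x-\cdot)$ play the role of quasi Wannier functions. Define
$$\psi(x)=\int\chi_{20r}(x-y)\varphi(y)a_y\,dy,\qquad A(x)=\psi(x)^2\Psi,$$
$$\Psi_2'(x,y)=\Psi_2(x,y)-\varphi(x)\varphi(y)A(y).$$
The frequencies of $A$ are at most $1/(5r)$. By Cauchy–Schwarz, $\|\psi(x)^p\Xi\|\le C\|\nu(x)^{p/2}\Xi\|$ for $p=1,2$ and any Fock vector $\Xi$.

Let $Z_0=1-\varphi\chi(20rD)\varphi$, and let $\Theta$ have the scalar fibres $\chi(20rk)$. Then
$$\|Z_0u\|^2+\|(1-\Theta)u\|^2+r^2\|\nabla\chi(20rD)\varphi u\|^2\le Cr^2\langle u,\mathfrak du\rangle. \tag{5.1}$$
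This is checked in each fibre. One has $\mathfrak d(k)\ge c\min(|k|^2,r^{-2})$. Near zero one also has $\mathfrak d(k)\ge r^{-2}(1-\pi_0(k))$ and $\|\pi_0(k)-\pi_0(0)\|\le C|k|$.

**Lemma 5.1.** *We have $\|A\|_\Lambda^2\le C\mu^2$, $\;\|\nabla A\|_\Lambda^2\le C\mu\mathcal D+C\mu^{10}$, and*
$$r^{-3}⨍ dx\int_{\mathbb R^3}\langle(x-y)/r\rangle^{-12}\|\Psi_2'(x,y)\|^2dy\le C\delta^2\mathcal D+C\mu^{10}.$$

*Proof.* The first two bounds follow from Corollary 4.3 and (5.1), since $\nabla A=2\psi\nabla\psi\,\Psi$. For the third, write
$$\Psi_2'=a_x(Z_0\Psi_1)(y)+\varphi(y)\psi(y)(Z_0\Psi_1)(x)+\varphi(x)\varphi(y)\psi(y)\big(\psi(x)-\psi(y)\big)\Psi .$$
In the first term, the weighted integral of $a_x^*a_x$ is at most $r^3\nu(y)$. In the other two, bound $\psi(y)^*\psi(y)$ by $C\nu(y)$. In the last one, also integrate $\nabla\psi$ along the segment $[x,y]$, on which $\nu(y)\le C\langle(x-y)/r\rangle^4\nu(\cdot)$. By Corollary 4.3 and (5.1), each term contributes at most $C\mu r^2\mathcal D+C\mu^{10}$. ∎

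### 5.2. The Feshbach–Schur estimate

Put
$$\beta=\delta^{3/2},\qquad I=\int\frac{\chi(rk)^2}{k\cdot Mk}\,đk,\qquad g_r=g+\tfrac12g^2I,$$
$$W=\chi_r*\chi_r,\qquad\mathcal W=\langle\Psi_2,W(x-y)\Psi_2\rangle_\Lambda .$$
Note that $I\le C/r$.

**Proposition 5.2.** *For small $\delta$,*
$$\frac{E_N}{|\Lambda|}\ge(1-\beta)\langle\Psi_1,L^2h\Psi_1\rangle_\Lambda+\frac\beta2\mathcal D+\frac{g_r}2\mathcal W-C\delta^{1/2}\mu^{5/2}-C_\delta\mu^3 .$$

*Proof.* Call a quantity *negligible* if its modulus is at most $C\delta^2\mathcal D+C_\delta\mu^3$. Examples are $\mu^{3/2}\mathcal D^{1/2}$ and $\mu\|\nabla A\|_\Lambda$. We write $\simeq$ and $\gtrsim$ for relations that hold up to negligible terms. We start from
$$E_N/|\Lambda|=\langle\Psi_1,h\Psi_1\rangle_\Lambda+\tfrac12\langle\Psi_2,v\Psi_2\rangle_\Lambda .$$

**Step 1: the interaction.** Expand $\|v^{1/2}(\Psi_2-F(x,y)A(x))\|_\Lambda^2\ge0$ and use (1.1). This gives
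$$\tfrac12\langle\Psi_2,v\Psi_2\rangle_\Lambda\ge{\rm Re}\langle\Psi_2,G(x,y)A(x)\rangle_\Lambda-\tfrac12\langle F,vF\rangle_{\mathcal Y}\|A\|_\Lambda^2 .$$
Since $\Psi_2$ is symmetric, Lemma 3.1 lets us replace $G(x,y)A(x)$ by $\frac12j(x,y)(A(x)+A(y))$. Applying (1.1) at fixed $y-x$ gives
$$⨍ dx\int_{\mathbb R^3}\langle x-y\rangle^4|j(x,y)|^2\|A(x)-A(y)\|^2dy\le C\|\nabla A\|_\Lambda^2. \tag{5.2}$$
As $\rho^{(2)}\le C\mu^2$, replacing $A(y)$ by $A(x)$ costs at most $C\mu\|\nabla A\|_\Lambda$. With $J(x)=\int j(x,y)a_y^*A(x)\,dy$, we get
$$\tfrac12\langle\Psi_2,v\Psi_2\rangle_\Lambda\gtrsim{\rm Re}\langle\Psi_1,J\rangle_\Lambda-\tfrac12\langle F,vF\rangle_{\mathcal Y}\|A\|_\Lambda^2. \tag{5.3}$$

**Step 2: the Schur complement.** On the range of $1-L^2$ we have $h\ge cr^{-2}$. So for small $\delta$ the operators
$$T=(1-L^2)(h-\beta r^{-2}),\qquad S=(1-L^2)(h-\beta r^{-2})^{-1}$$
are nonnegative; we set $S=0$ where $L=1$. Moreover $h\ge(1-\beta)L^2h+\beta\mathfrak d+T$. Completing a square gives
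$$\langle\Psi_1,T\Psi_1\rangle_\Lambda+{\rm Re}\langle\Psi_1,J\rangle_\Lambda\ge{\rm Re}\langle\Psi_1,L^2J\rangle_\Lambda-\tfrac14\langle J,SJ\rangle_\Lambda. \tag{5.4}$$
Normal ordering gives $\langle J,SJ\rangle_\Lambda=R_2+R_3$. Writing $A=\sum_pA_pe^{ipx}$, the two terms are
$$R_2=\sum_pb(p)\|A_p\|^2,\qquad b(p)=\int{\rm Tr}\,\mathcal J(k-p)^*S(k)\mathcal J(k-p)\,đk,$$
$$R_3=⨍ dx\int_\Lambda S(x,x')\big\langle(\mathcal Ja)(x')A(x),(\mathcal Ja)(x)A(x')\big\rangle\,dx' .$$

**Step 3: the term $R_2$.** The bound $\|S(k)\|\le C|k|^{-2}$ is integrable and $\mathcal J$ is smooth. Hence $|b(p)-b(0)|\le C|p|$, and $R_2\simeq b(0)\|A\|_\Lambda^2$. Furthermore,
$$\|S(k)-(1-L(k)^2)h(k)^{-1}\|\le C\beta r^{-2}(|k|+r^{-1})^{-4},\qquad\|\pi_0(k)\mathcal J(k)\|_{\rm HS}^2=g^2+O(|k|).$$
By Lemma 3.1,
$$b(0)=2\langle\eta,h^{(2)}\eta\rangle_{\mathcal Y}-g^2I+O(\beta r^{-1}+r^{-2}).$$
Since $\beta\mu^2/r=\delta^{1/2}\mu^{5/2}$, formula (3.1) gives
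$$-\tfrac14R_2-\tfrac12\langle F,vF\rangle_{\mathcal Y}\|A\|_\Lambda^2\gtrsim\big(-\tfrac g2+\tfrac14g^2I\big)\|A\|_\Lambda^2-C\delta^{1/2}\mu^{5/2}. \tag{5.5}$$

**Step 4: the term $R_3$.** Let $f_z=\chi_{5r}(\cdot-z)$, so that $A(x)=\int f_z(x)A(z)\,dz$. Put $u_z=\psi(z)^2\mathcal J\Psi_1$. The operator $S$ is real and symmetric, so
$$R_3=⨍ dz\int_\Lambda\langle f_{z'}u_z,Sf_zu_{z'}\rangle_{L^2}\,dz' .$$
For any $r$-local $S'$, (1.3) and the decay of $f_z$ give
$$|\langle f_{z'}u,S'f_zu'\rangle_{L^2}|\le Cr^{-6}\theta_r(z-z')\,\|\theta_r(\cdot-z)^{1/2}u\|_{L^2}\,\|\theta_r(\cdot-z')^{1/2}u'\|_{L^2}.$$

Split $u_z=u_z^0+u_z^1$ according to $\Psi_1=\Theta\Psi_1+(1-\Theta)\Psi_1$. The function $f_{z'}u_z^0$ only contains quasi-momenta $|k|\le1/(2r)$. In the three terms that contain $u^0$, we may therefore replace $S$ by $\chi(2rk)S(k)$. This operator is $r$-local, because $S(k)\pi_0(k)=0$ for $|k|\le1/r$. In the fourth term we use that $r^{-2}S$ is $r$-local.

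Corollary 4.3 with $p=2$, together with (5.1), now gives
$$|R_3|\le C\mu^2\big(\|\Psi_1\|_\Lambda^2+r^2\|(1-\Theta)\Psi_1\|_\Lambda^2\big)+Cr^2\mu^{10}\le C\mu^3+C\delta^4\mathcal D .$$
So $R_3$ is negligible.

**Step 5: the window term.** The quantity $\langle\Psi_1,L^2J\rangle_\Lambda$ is the scalar product of $\Psi_2$ with the Fock-valued kernel of $L^2A\mathcal J$. Write this kernel as
$$g\varphi(x)W(x-y)\varphi(y)A(y)+K(x,y),\qquad K=\sum_pA_pe^{ipx}K_p(x,y).$$
The periodic kernel $K_p$ has the fibres
$$\chi(r(k+p))^2\big[\pi_0(k+p)\mathcal J(k)-g\pi_0(0)\big].$$
They are supported in $|k|\le3/r$. By Lemma 3.1, their derivatives of order $\alpha$ are $O(r^{|\alpha|-1})$ in Hilbert–Schmidt norm. Plancherel's formula gives
$$⨍ dx\int_{\mathbb R^3}\langle(x-y)/r\rangle^{12}\|K(x,y)\|^2dy\le Cr^{-5}\mu^2 .$$
By Lemma 5.1, $\langle\Psi_2',K\rangle_\Lambda$ is negligible.

Next, $L\varphi=\varphi$, $W*\varphi^2=1$ and (3.2) imply
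$$\int\varphi(x)K(x,y)\,dx=\int\varphi(x)j(x,y)\big(A(x)-A(y)\big)\,dx .$$
So $\langle\Phi A(y),K\rangle_\Lambda$ is negligible, by (5.2). We may therefore drop $K$.

By (1.1), $\langle\Phi A(y),W\Phi A(y)\rangle_\Lambda=\|A\|_\Lambda^2$. Using Lemma 5.1 once more,
$${\rm Re}\langle\Psi_1,L^2J\rangle_\Lambda-\tfrac g2\|A\|_\Lambda^2\simeq\tfrac g2\mathcal W-\tfrac g2\langle\Psi_2',W\Psi_2'\rangle_\Lambda\simeq\tfrac g2\mathcal W. \tag{5.6}$$
The same lemma and $I\le C/r$ give $I\|A\|_\Lambda^2\simeq I\mathcal W$.

Combine (5.3)–(5.6), and choose $\delta$ so small that $C\delta^2\le\beta/2$. ∎

## 6. The one band effective Hamiltonian

### 6.1. The envelope of a one-particle state

**Lemma 6.1.** *For $u\in L^2(\Lambda)$ let $u_1=\chi(rD)(\varphi u)$. Then*
$$\big\|\chi_r*|u|^2-|u_1|^2\big\|_{L^1}\le Cr^2\langle u,\mathfrak du\rangle,\qquad\|M^{1/2}\nabla u_1\|^2\le\langle u,L^2hu\rangle+Cr^{-1}\langle u,\mathfrak du\rangle .$$

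*Proof.* Write $u=\varphi u_0+u'$, with $u_0=\chi(20rD)\varphi u$ and $u'=Z_0u$. Inspection of the frequencies shows that $\chi_r*(\varphi^2u_0)=u_0$ and $\chi_r*(\varphi^2|u_0|^2)=|u_0|^2$. So the first difference equals
$$2{\rm Re}\big[\chi_r*(\bar u_0\varphi u')-\bar u_0\,\chi_r*(\varphi u')\big]+\chi_r*|u'|^2-|\chi_r*(\varphi u')|^2 .$$
Its $L^1$ norm is at most $C(r\|\nabla u_0\|\,\|u'\|+\|u'\|^2)$, and (5.1) applies.

The second bound follows from $(k\cdot Mk)\pi_0(0)=\lambda(k)\pi_0(k)+O(|k|^3)$. ∎

### 6.2. The zero-point energy

Put
$$\rho_0=\mu/g_r,\qquad\chi^i=\chi_r(\cdot-x_i),\qquad q=\sum_i\chi^i-\rho_0,\qquad Q=\mathbb E⨍ q^2 .$$
Then $|N/|\Lambda|-\rho_0|\le Q^{1/2}$, and
$$\frac{g_r}2\mathcal W-\frac{\mu N}{|\Lambda|}=\frac{g_r}2Q-\frac{\mu^2}{2g_r}-\frac{g_rN}{2|\Lambda|}\int\chi(rk)^2\,đk. \tag{6.1}$$

Let $m(k)=(1-\beta)\,k\cdot Mk$. Fix $0<s<1$ and an even function $\kappa\in C_c^\infty(\mathbb R^3\setminus\{0\})$ with $0\le\kappa\le1-s$. Define
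$$y(k)=\tfrac12\kappa(k/\sqrt\mu)\Big(\sqrt{1+2\mu/m(k)}-1\Big).$$
Then $m(y+y^2)\le(1-s)\mu/2$.

**Proposition 6.2.** *For small $\mu$, with $C''$ depending on $\delta$, $s$ and $\kappa$,*
$$(1-\beta)\langle\Psi_1,L^2h\Psi_1\rangle_\Lambda+\frac\beta2\mathcal D+\Big(1-\frac s2\Big)\frac{g_r}2Q\ge\int\chi(rk)^2m(k)y(k)\,đk-C''(\mu^{3/2}Q^{1/2}+\mu^3).$$

*Proof.* Let $\widetilde\nabla=((1-\beta)M)^{1/2}\nabla$, and introduce the Fourier multipliers
$$\mathsf a=\rho_0^{-1}m(D)y(D),\qquad\mathsf b=\rho_0^{-1}\widetilde\nabla y(D).$$
The kernels of $\mathsf a$ and $\sqrt\mu\,\mathsf b$ have $L^1$ norm at most $C'$. Here and below $C'$ may depend on $\delta$ and $\kappa$. Also
$$\mathsf a+\rho_0\mathsf b^*\mathsf b\le(1-s)g_r/2. \tag{6.2}$$
Take $t=2^{-n}\mu$ with $n_0<n\le2n_0$, where $n_0$ is chosen below. Let $\tau(z)=\max(-t,\min(z,t))$ and $q_t=\tau(q)$.

**Step 1.** The real vector field $Y_i=\mathsf b\,\tau(q-\chi^i)$ does not depend on $x_i$. Put
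$$U_i=\widetilde\nabla\cdot Y_i-|Y_i|^2=-\mathsf a\,\tau(q-\chi^i)-|Y_i|^2 .$$
Then $\|U_i\|_\infty\le C't$. Expanding $\|\widetilde\nabla u_1+Y_iu_1\|^2\ge0$ gives Barta's inequality $\|\widetilde\nabla u_1\|^2\ge\int U_i|u_1|^2$.

Apply this and Lemma 6.1 to $\Psi$ as a function of $x_i$, and sum over $i$:
$$(1-\beta)\langle\Psi_1,L^2h\Psi_1\rangle_\Lambda+C'(r^{-1}+tr^2)\mathcal D\ge\mathbb E\sum_i⨍\chi^iU_i. \tag{6.3}$$

**Step 2.** We have $\sum_i|\chi^i|\le C\nu$. For small $\mu$ we also have $\|\chi^i\|_\infty\le C'\mu^{3/2}\le t/2$. Hence
$$|\tau(q-\chi^i)-q_t+\chi^i|\le|\chi^i|\,1_{|q|>t/2}\le2|\chi^i||q|/t,\qquad|Y_i-\mathsf bq_t|\le C'\mu .$$
Since $\mathsf a$ annihilates constants, it follows that
$$\sum_i⨍\chi^iU_i\ge\sum_i⨍\chi^i\,\mathsf a\chi^i-⨍ q\,\mathsf aq_t-⨍(\rho_0+q)|\mathsf bq_t|^2-C'⨍\nu\Big(\frac{\mu^{3/2}|q|}t+\mu|\mathsf bq_t|+\mu^2\Big).$$

The first term on the right equals $\int\chi(rk)^2my\,đk$, up to $C'\mu^{3/2}Q^{1/2}$. By Corollary 4.3, the expectation of the last integral, with its constant, is at most $C'4^{n_0}(\mu^{3/2}Q^{1/2}+\mu^3)$.

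For the two middle terms, use (6.2), $\|\mathsf aq_t\|_\infty\le C't$ and $\|\mathsf bq_t\|_\infty\le C't\mu^{-1/2}$:
$$⨍ q\,\mathsf aq_t+⨍(\rho_0+q)|\mathsf bq_t|^2\le\Big((1-s)\frac{g_r}2+C'2^{-n_0}\Big)⨍ q^2+C'⨍ t|q|\,1_{|q|>t}.$$

**Step 3.** Average over the $n_0$ values of $t$. They are dyadic, so the average of $t|q|1_{|q|>t}$ is at most $2q^2/n_0$. Choose $n_0$ so large that the errors proportional to $Q$ are at most $sg_rQ/4$, and that $C'tr^2\le\beta/4$. For small $\mu$ we also have $C'/r\le\beta/4$. Then (6.3) gives the claim. ∎

### 6.3. Proof of Theorem 2.2(i)

Combine Propositions 5.2 and 6.2 with (6.1). The remaining term $sg_rQ/4$ absorbs the errors $\mu^{3/2}Q^{1/2}$, at a cost $O(\mu^3)$. Also
$$-\frac{\mu^2}{2g_r}=-\frac{\mu^2}{2g}+\frac{\mu^2I}4+O_\delta(\mu^3).$$
Substitute $k=\sqrt\mu\,p$, let $\mu\to0$, and then let $\kappa\to1$. We obtain
$$\liminf_{\mu\to0}\,\liminf_{l\to\infty}\frac{\Omega_\Lambda(\mu)+\mu^2/(2g)}{\mu^{5/2}}\ge\frac12\int\chi(\delta p)^2\Big(\sqrt{m(p)^2+2m(p)}-m(p)-1+\frac1{2p\cdot Mp}\Big)đp-C\delta^{1/2}.$$
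The derivative of $\sqrt{m^2+2m}-m$ lies between $0$ and $1/(2m^2)$. So replacing $m(p)$ by $p\cdot Mp$ costs at most $C\beta/\delta=C\delta^{1/2}$. As $\delta\to0$, the right side therefore tends to $c_M$.

Finally, $E_{N'}\ge|\Lambda|\,\Omega_\Lambda(\mu)+\mu N'$ for every $N'$. The choice $\mu=g\rho$ proves (i). ∎

## 7. The dressed trial state

Let $H=\bigoplus_NH_N$, and let $\mathcal N$ be the number operator. Fix a small $s>0$. In this section the $O$ and $o$ terms in $\mu$ may depend on $s$.

### 7.1. Softening the interaction

**Lemma 7.1.** *There are a power of two $R$, a finite dimensional space $\mathcal M$ spanned by real $H^2$ functions supported in the interior of $R\mathcal C$, and a real symmetric $\zeta_0\in\mathcal M\otimes\mathcal M$ such that*
$$2\langle\Phi,\zeta_0\rangle_{L^2(\mathbb R^6)}=\|\zeta_0\|_{L^2(\mathbb R^6)}^2,\qquad\mathcal E(\zeta)\le g+s .$$
*Here $\zeta$ is the sum of the diagonal $R\Gamma$-translates of $\zeta_0$, and $\mathcal E$ is computed for the lattice $R\Gamma$.*

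*Proof.* Take a real symmetric $\zeta_1\in C_c^\infty(\mathcal Y)$ with $\mathcal E(\zeta_1)\le g+s/4$. Take a smooth $0\le\vartheta\le1$, supported in the interior of $\mathcal C$ and equal to $1$ off a set of small measure. Put $\vartheta_R=\vartheta(\cdot/R)$.

For large $R$, the periodization of $(\vartheta_R\otimes\vartheta_R)\zeta_1$ has energy less than $g+s/2$. By approximation in $H^1$, so does the periodization of a symmetric finite sum $\zeta_2$ of products of test functions on $R\mathcal C$. Both $\|\zeta_2\|^2$ and $\langle\Phi,\zeta_2\rangle$ are $O(R^3)$.

Set $\zeta_0=\zeta_2+t(\vartheta_R\varphi)^{\otimes2}$. Since $\langle\Phi,(\vartheta_R\varphi)^{\otimes2}\rangle\ge cR^6$, the intermediate value theorem gives a $t=O(R^{-3})$ for which the constraint holds. By (1.2), the added term has energy $O(t^2R^4)$ per cell, which is harmless for large $R$. ∎

From now on we replace $\Gamma$ by $R\Gamma$. This changes neither $M$, $\eta$ nor $g$, and Lemma 3.1 still applies.

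Let $\mathcal M_c$ be the translate of $\mathcal M$ to the cell $c$. On the Fock space over $\mathcal M_c$, define a unitary $u_c$. On the two-particle sector it is the translate of the reflection $1-2|\zeta_0\rangle\langle\zeta_0|/\|\zeta_0\|^2$, or the identity if $\zeta_0=0$. On all other sectors it is the identity.

Let $U=\bigotimes_cu_c$, acting trivially on the remaining modes. It conserves the particle number in each cell. By Lemma 7.1, its two-particle part satisfies $U_2\Phi=\Phi-\zeta$. The two-body operator
$$w=U_2(h^{(2)}+v)U_2-h^{(2)}$$
is real, bounded, periodic and of finite range.

**Lemma 7.2.** *Let $n_{cc'}$ count the particles in $c\cup c'$. Then*
$$U^*HU\le\sum_ih_i+\sum_{i<i'}w_{ii'}+C_s\sum_{c,c'}n_{cc'}(n_{cc'}-1)(n_{cc'}-2),$$
*where the last sum runs over pairs of cells within the range of $v$. Moreover, $F'=U_2F$ and $\eta'=\Phi-F'$ satisfy*
$$h^{(2)}\eta'=wF',\qquad\langle\Phi,wF'\rangle_{\mathcal Y}=g,\qquad\langle\Phi,w\Phi\rangle_{\mathcal Y}\le g+s. \tag{7.1}$$

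*Proof.* The operator $h$ is local. It therefore differs from its compression to $(\bigoplus_c\mathcal M_c)^\perp$ by a sum of finite rank operators, one in each cell. The second quantization of the compression commutes with $U$.

Hence $U^*HU-\sum_ih_i$ is a sum of operators $T_{cc'}$ on the Fock spaces over $c\cup c'$. Each of them conserves $n_{cc'}$, vanishes for $n_{cc'}\le1$, and is bounded by $C_sn_{cc'}^2$. Subtract from $T_{cc'}$ the pair interaction defined by its two-particle restriction. The difference vanishes for $n_{cc'}\le2$, and the restrictions add up to $w$. This proves the inequality.

The first identity in (7.1) is $(h^{(2)}+w)F'=U_2(h^{(2)}+v)F=0$. The function $\eta'-\eta$ lies in $H^2(\mathcal Y)$ and has compact support. So $\langle\Phi,h^{(2)}(\eta'-\eta)\rangle_{\mathcal Y}=0$, which gives the second identity. Finally, $\langle\Phi,w\Phi\rangle_{\mathcal Y}=\mathcal E(\zeta)$. ∎

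### 7.2. Proof of Theorem 2.2(ii)

**Step 1: a quasi-free state.** Now let $\rho_0=\mu/g$. Define real symmetric periodic operators by
$$\xi(k)=1_{|k|\le k_0}\Big(\frac\mu{2\lambda(k)}-\frac{\mu\,1_{|k|>s\sqrt\mu}}{2\sqrt{\lambda(k)^2+2\mu\lambda(k)}}\Big)\pi_0(k),$$
$$\alpha=\xi-\rho_0\eta',\qquad\gamma=\sqrt{\tfrac14+\alpha^2}-\tfrac12 .$$
By Lemma 3.1, the singularities at $k=0$ cancel in $\alpha$; we set $\alpha(0)=0$. The fibres of $\alpha$ are bounded and almost everywhere continuous with values in $H^2$. So the Riemann sums below converge as $l\to\infty$.

Since $\gamma+\gamma^2=\alpha^2$, there is a pure quasi-free state $\Xi$ with mean field $\sqrt{\rho_0}\,\varphi$ and centred two-point functions $\gamma$ and $\alpha$. Our trial state is $U\Xi$.

With $m=p\cdot Mp$, put
$$\alpha_s(p)=-\frac{1_{|p|>s}}{2\sqrt{m^2+2m}},\qquad\gamma_s(p)=\frac{1_{|p|>s}}2\Big(\frac{m+1}{\sqrt{m^2+2m}}-1\Big),\qquad n_s=\int\gamma_s\,đp .$$
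The number $n_s$ is bounded uniformly in $s$.

As $\mu\to0$, $\alpha(\sqrt\mu\,p)\to\alpha_s(p)\pi_0(0)$ in Hilbert–Schmidt norm. Hence $\gamma(\sqrt\mu\,p)\to\gamma_s(p)\pi_0(0)$ in trace norm. On the Brillouin zone we have ${\rm Tr}\,\gamma\le\|\alpha\|_{\rm HS}^2\le C_s\langle p\rangle^{-4}$. By dominated convergence,
$$\gamma=\mu^{3/2}\big(n_s|\varphi\rangle\langle\varphi|+o(1)\big)\qquad\text{locally in trace norm}. \tag{7.2}$$
Integrating the fibre norms also shows that $\alpha=O(\mu)$ and $\xi=O(\mu^{3/2})$, locally in Hilbert–Schmidt norm.

**Step 2: its energy.** By these bounds and Wick's theorem, the three-body term in Lemma 7.2 contributes $O(\mu^3)$ per unit volume.

Let $P_+$ be the symmetrizer. The two-particle density matrix of $\Xi$ is
$$|\rho_0\Phi+\alpha\rangle\langle\rho_0\Phi+\alpha|+P_+\big(4\rho_0|\varphi\rangle\langle\varphi|\otimes\gamma+2\gamma\otimes\gamma\big)P_+ .$$
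By (7.1) and (7.2), its second part contributes at most $(2+2s/g)\,n_s\mu^{5/2}+o(\mu^{5/2})$ to the interaction energy density.

For the first part, write $\rho_0\Phi+\alpha=\rho_0F'+\xi$. The cross terms cancel by (7.1), so
$$\int{\rm Tr}\,h\alpha^2\,đk+\tfrac12\langle\rho_0\Phi+\alpha,w(\rho_0\Phi+\alpha)\rangle_{\mathcal Y}=\tfrac12g\rho_0^2+\int{\rm Tr}\,h\xi^2\,đk+\tfrac12\langle\xi,w\xi\rangle_{\mathcal Y}.$$
The last term is $O(\mu^3)$.

The one-body energy is $\int{\rm Tr}\,h(\alpha^2-\gamma^2)\,đk$, and the density is $\rho'=\mu/g+(n_s+o(1))\mu^{3/2}$. Apply dominated convergence to ${\rm Tr}\,h\xi^2$, and Fatou's lemma to ${\rm Tr}\,h\gamma^2\ge\lambda\,{\rm Tr}\,\gamma^2$. This gives
$$\limsup_{l\to\infty}\frac{\langle U\Xi,(H-\mu\mathcal N)U\Xi\rangle}{|\Lambda|}\le-\frac{\mu^2}{2g}+\mu^{5/2}\Big(\int\Big[m\Big(\frac1{2m}+\alpha_s\Big)^2-m\gamma_s^2+\gamma_s\Big]đp+Cs+o(1)\Big).$$
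For $|p|>s$ the bracket equals $\frac1{4m}+\alpha_s+(m+1)\gamma_s$. This is the integrand defining $c_M$ in (2.1), including the factor $\frac12$. The region $|p|\le s$ contributes at most $Cs$. So the integral is at most $c_M+Cs$, with $C$ independent of $s$.

**Step 3: fixing the particle number.** Given a small $\rho$, choose $\mu=g\rho-g(n_s-s)(g\rho)^{3/2}$. Then
$$\rho'=\rho+(s+o(1))(g\rho)^{3/2}>\rho .$$
By Wick's theorem, the variance of $\mathcal N$ in $\Xi$, and hence in $U\Xi$, is $O(|\Lambda|)$. So if $N/|\Lambda|\to\rho$, the probability that $\mathcal N\ge N$ tends to one.

The energies $E_N$ are nonnegative and nondecreasing in $N$, because $h\ge0$ and $v\ge0$. Therefore
$$e_+(\rho)\le\mu\rho'-\frac{\mu^2}{2g}+(c_M+Cs+o(1))\mu^{5/2}\le\tfrac12g\rho^2+(c_M+Cs+o(1))(g\rho)^{5/2},$$
where we used $\mu\rho'-\mu^2/(2g)\le g\rho'^2/2$. Letting $\rho\to0$ and then $s\to0$ proves (ii). This completes the proof of Theorem 2.2. ∎

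## References

[BBCOS] G. Basti, M. Brooks, S. Cenatiempo, A. Olgiati, B. Schlein, *Lee–Huang–Yang energy for dilute Bose gases: an upper bound for general potentials*, arXiv:2609.25314.

[BCS] G. Basti, S. Cenatiempo, B. Schlein, *A new second-order upper bound for the ground state energy of dilute Bose gases*, Forum Math. Sigma 9 (2021).

[BFS] B. Brietzke, S. Fournais, J. P. Solovej, *A simple 2nd order lower bound to the energy of dilute Bose gases*, Commun. Math. Phys. 376 (2020).

[Br] M. Brooks, *Diagonalizing Bose gases in the Gross–Pitaevskii regime and beyond*, Commun. Math. Phys. 406 (2025).

[CHP] H. D. Cornean, B. Helffer, R. Purice, *Peierls' substitution for low lying spectral energy windows*, J. Spectr. Theory 9 (2019).

[D] F. J. Dyson, *Ground-state energy of a hard-sphere gas*, Phys. Rev. 106 (1957).

[ESY] L. Erdős, B. Schlein, H.-T. Yau, *Ground-state energy of a low-density Bose gas: a second-order upper bound*, Phys. Rev. A 78 (2008).

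[FS] S. Fournais, J. P. Solovej, *The energy of dilute Bose gases*, Ann. of Math. 192 (2020); part II, Invent. Math. 232 (2023).

[KS] W. Kirsch, B. Simon, *Comparison theorems for the gap of Schrödinger operators*, J. Funct. Anal. 75 (1987).

[LHY] T. D. Lee, K. Huang, C. N. Yang, *Eigenvalues and eigenfunctions of a Bose system of hard spheres and its low-temperature properties*, Phys. Rev. 106 (1957).

[LS] E. H. Lieb, R. Seiringer, *Derivation of the Gross–Pitaevskii equation for rotating Bose gases*, Commun. Math. Phys. 264 (2006).

[LSS] E. H. Lieb, R. Seiringer, J. P. Solovej, *Ground-state energy of the low-density Fermi gas*, Phys. Rev. A 71 (2005).

[LuS] D. Lundholm, R. Seiringer, *Fermionic behavior of ideal anyons*, Lett. Math. Phys. 108 (2018).

[LY] E. H. Lieb, J. Yngvason, *Ground state energy of the low density Bose gas*, Phys. Rev. Lett. 80 (1998).

[MNW] N. Mokrzański, M. Napiórkowski, J. Wojtkiewicz, *Ground state energy of the dilute Bose–Hubbard gas on Bravais lattices*, arXiv:2602.16566.

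[SC] L. Saloff-Coste, *Uniformly elliptic operators on Riemannian manifolds*, J. Differential Geom. 36 (1992).

[YY] H.-T. Yau, J. Yin, *The second order upper bound for the ground energy of a Bose gas*, J. Stat. Phys. 136 (2009).
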